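\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Scalar Curvature Rigidity with Generic Holonomy]{Scalar Curvature Rigidity and Positive Mass for Ricci Flat Manifolds with Generic Holonomy}
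\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a closed spin Einstein manifold of positive scalar curvature. We show that for large $k$, Böhm's complete Ricci flat metric on $\R^{k+1}\times N$ shares the scalar curvature rigidity of Euclidean space, although its holonomy is $SO(n)$. Among spin manifolds of arbitrary topology it satisfies the positive mass theorem with rigidity, the Shi--Tam inequality, and $L^p$ rigidity in the sharp range $p\leq\frac{n}{n-2}$. The mass inequality also holds for the Ricci flat cone over $S^k\times N$. The proof replaces Witten's harmonic spinor by a solution of a non-linear Dirac equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $(N^q,g_N)$ be a closed connected spin manifold with $Ric=g_N$. For $k\geq2$, Böhm \cite{Bohm} constructed a complete Ricci flat metric
\begin{equation}\label{bohm}
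g_X=dr^2+A(r)^2g_{S^k}+B(r)^2g_N\qquad\text{on } X=\R^{k+1}\times N .
\end{equation}
With $n=k+1+q$, its tangent cone at infinity is
\begin{equation}\label{cone}
g_C=dr^2+\frac{r^2}{n-2}\big((k-1)g_{S^k}+g_N\big).
\end{equation}
The holonomy group of $g_X$ is $SO(n)$, so $X$ carries no parallel spinor. We say that $(M,g)$ is \emph{modeled on $X$} if it is a smooth, complete, connected spin manifold without boundary in which the complement of a compact set has been identified with $\{r>r_0\}\subset X$. Our first result is the following.

\begin{thm}\label{rigidity}
There is a $k_0(N)$ such that for $k\geq k_0$ and some $\epsilon(n)>0$ the following holds. If $(M,g)$ is modeled on $X$ and
\begin{enumerate}
\item $R_g\geq0$,
\item $\limsup_{r\to\infty}|g-g_X|<\epsilon$,
\item $g-g_X\in L^p$ near infinity for some $1\leq p\leq\frac{n}{n-2}$,
\end{enumerate}
then $(M,g)$ is isometric to $(X,g_X)$.
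\end{thm}

The range of $p$ is sharp, as one sees from conformal changes by superharmonic functions of the form $1+O(r^{2-n})$.

Appleton \cite{App} proved $L^p$ rigidity for $L^\infty$-small perturbations of Euclidean space and $p<\frac n{n-2}$. Kröncke and Petersen \cite{KP} extended this, in the same range of $p$, to small perturbations of integrable ALE manifolds with a parallel spinor. For recent Euclidean results under pointwise decay see \cite{MY}, \cite{YZ} and \cite{CLW}.

Behind these results lies the question of which Ricci flat manifolds obey a positive mass theorem like that of Schoen--Yau \cite{SY} and Witten \cite{Wit}. Not every Ricci flat end does \cite{LeB}. Witten's proof extends to backgrounds with a parallel spinor (\cite{Dahl}, \cite{Dai}). For general backgrounds, Dahl and Kröncke \cite{DK} relate rigidity under small, compactly supported deformations to linear stability. Hall, Haslhofer and Siepmann \cite{HHS}, following Ilmanen, relate positivity of mass on Ricci flat cones to Perelman's $\lambda$-functional and to uniqueness of Ricci flow. In the asymptotically hyperbolic setting, Brendle and Hung \cite{BH} proved a global theorem for the Horowitz--Myers metrics by a method based on their toral infinity. To our knowledge, no positive mass theorem was known for a complete Ricci flat manifold with holonomy $SO(n)$. We prove one, and deduce theorem \ref{rigidity} from it.

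Let $(M,g)$ be modeled on $X$ and put $h=g-g_X$. We call $g$ \emph{asymptotic to $g_X$} if near infinity
\begin{equation}\label{decay}
|h|\to0\qquad\text{and}\qquad |\nabla h|+r^{-1}|h|\in L^2\cap L^n .
\end{equation}
This holds under the usual assumption $|h|+r|\nabla h|=O(r^{-\tau})$ with $\tau>\frac{n-2}2$. Let $\eta_\rho$ be the radial cut-off function of section \ref{notation}. The \emph{mass} is the limit of the averaged ADM integrals,
\begin{equation}\label{massdef}
\mass(g)=\lim_{\rho\to\infty}\mass_\rho,\qquad \mass_\rho=-\int\ip{\dv h-d\tr h}{d\eta_\rho}\,\mathrm{d}V_{g_X}.
\end{equation}
We make the same definitions with $g_C$ in place of $g_X$.

\begin{thm}\label{pmt}
Let $k\geq k_0(N)$ and let $(M,g)$ be modeled on $X$ with $R_g\geq0$.
\begin{enumerate}[(i)]
\item If $g$ is asymptotic to $g_X$, then $\mass(g)$ exists in $[0,\infty]$. If it vanishes, then $(M,g)$ is isometric to $(X,g_X)$.
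\item If $g$ is asymptotic to $g_C$, then its mass relative to $g_C$ exists in $[0,\infty]$.
\end{enumerate}
\end{thm}

When $N$ is a sphere, part (ii) is a scalar curvature counterpart of the fact that minimal cones over products of spheres minimize area in high dimensions, which goes back to \cite{BDG}. Some restriction on $k$ is to be expected, since the cone (\ref{cone}) is unstable for $n<10$ \cite{HHS}. We assume no stability or symmetry of $N$. Our proof does not give the optimal $k_0$, and it needs the spin condition.

There is also a quasi-local statement. Write $X_\rho=\{r\leq\rho\}$ and $\Sigma_\rho=\partial X_\rho$, and let $H_0$ be the mean curvature of $\Sigma_\rho$ in $X$.

\begin{thm}\label{shitam}
Let $k\geq k_0(N)$ and $\rho>0$. Let $(M,g)$ be a compact connected spin manifold with $R_g\geq0$, whose boundary is isometric to $\Sigma_\rho$ and has mean curvature $H>0$. Then
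\begin{equation}
\int_{\partial M}H\leq\int_{\Sigma_\rho}H_0 ,
\end{equation}
with equality if and only if $M$ is isometric to $X_\rho$.
\end{thm}

For convex domains of $\R^n$ this is the theorem of Shi and Tam \cite{ST}. Upper bounds for general boundary metrics were recently found by Bär \cite{Bar26} and by Frenck, Hanke and Hirsch \cite{FHH}. Theorem \ref{shitam} determines the optimal bound and the optimal fill-in for the metrics $\Sigma_\rho$.

The idea of the proof is as follows. Restricting constant spinors along an isometric immersion, as in \cite{Bar98}, we obtain a spinor $\Psi_0$ of unit length on $X$. We arrange that its value determines the point and the frame at which it is evaluated. Although $\Psi_0$ is not parallel, the equation $Ric=0$ allows us to write the Witten integrand of any nearby spinor, on any manifold, as
\begin{equation}\label{idea}
|\nabla\Psi|^2-|D\Psi|^2=|\nabla\Psi-T(\Psi)|^2-|D\Psi-\sigma(\Psi)|^2+\dv Z(\Psi)+W(\Psi).
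\end{equation}
Here $W$ vanishes to second order on the set of values of $\Psi_0$. This is in the spirit of calibrations and of the superpotentials of \cite{FNSS}. We remove the negative square by solving a truncation of the equation $D\Psi=\sigma(\Psi)$. The same equation supplies a small vector field with positive divergence, and hence a Hardy inequality which needs no assumption on $M$. For large $k$ it absorbs $W$ and the truncation errors. The regime $k\to\infty$ is the one considered by Perelman in \cite[Section 6]{Per}.

Sections \ref{notation} and \ref{prelim} contain conventions and estimates for $g_X$ that are uniform in $k$. Section \ref{model} establishes (\ref{idea}), and section \ref{dirac} proves our main estimate on compact manifolds with boundary. The three theorems are derived in section \ref{final}.

\section{Notation}\label{notation}
Up to the end of section \ref{dirac}, $c$ and $C$ denote positive constants depending only on $N$ and on auxiliary choices made on $N$. In particular they do not depend on $k$. Constants $C_L$ may also depend on a large parameter $L$. We always assume that $k$ is large in terms of $N$ and $L$.

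We fix a smooth non-increasing function $\eta$ which equals $1$ near $(-\infty,1]$ and $0$ near $[2,\infty)$, and put $\eta_\rho=\eta(r/\rho)$. Mean curvature is the divergence of the outer normal $\nu$.

Clifford algebras are real, with relation $\xi\xi=|\xi|^2$, and their standard monomials are orthonormal. Thus left and right multiplication by a unit vector are symmetric isometries. A two-form $\gamma=\sum_{i<j\leq n}\gamma_{ij}e_ie_j$ acts with operator norm at most $\sqrt n|\gamma|$, as is seen from its normal form.

\section{Preliminaries}\label{prelim}

\subsection{Böhm's metrics in high dimensions}
We normalize $B(0)=1$. Also $A(0)=B'(0)=0$ and $A'(0)=1$. With $H_0=kA'/A+qB'/B$, the equation $Ric=0$ reads
\begin{gather}
(\log A)''+H_0(\log A)'=\frac{k-1}{A^2},\qquad(\log B)''+H_0(\log B)'=\frac1{B^2},\label{ode}\\
H_0^2-k(A'/A)^2-q(B'/B)^2=\frac{k(k-1)}{A^2}+\frac q{B^2}.\label{constraint}
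\end{gather}

\begin{lem}\label{odelemma}
There are functions $u,v,\kappa$ of $s\in(-\frac1{10},\infty)$, bounded by $C$ together with eight derivatives, with the following properties. The function $u$ vanishes at $0$ and increases to $1$, we have $|v-1|+|\kappa^2-q|\leq C/k$, and for $s=\log B$
\begin{equation}\label{uvk}
A^2=(k-1)uB^2,\qquad A\frac{ds}{dA}=uv,\qquad dr^2=dA^2+\kappa^2B^2ds^2 .
\end{equation}
\end{lem}

\begin{proof}
Define $u$ and $v$ by the first two equations. Then (\ref{constraint}) becomes
\[
\frac{k-1}{A'^2}=\Lambda(u,v):=\frac{k(k-1)+2kquv+q(q-1)u^2v^2}{k+qu},
\]
and (\ref{ode}) becomes
\[
\frac{du}{d\log A}=2u(1-uv),\qquad\frac{dv}{d\log A}=\Lambda(1-v)-2v(1-uv).
\]
Böhm's solution is the branch $u>0$ of the unstable manifold of the saddle $(0,\frac{k-1}{k+1})$.

Multiply this vector field by $\delta=1/k$. The result is smooth in $(u,v,\delta)$, and for $\delta=0$ it equals $(0,1-v)$. Thus $\{v=1\}$ is a normally hyperbolic curve of equilibria. By Fenichel's theorem \cite{Fen} it persists, over $-1\leq u\leq2$, as a locally invariant graph $v=v(u,\delta)$ of class $C^{10}$ in $(u,\delta)$ which contains all nearby equilibria. So the graph contains $(0,\frac{k-1}{k+1})$ and $(1,1)$. Since $uv$ is strictly increasing along the graph, the arc between these points is a single orbit. It is therefore Böhm's solution.

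On the graph we have $du/ds=2(1-uv)/v$. This equation extends $u$ to $s>-\frac1{10}$ and bounds the derivatives of $u$ and $v$. Finally, the last equation in (\ref{uvk}) holds with
\[
\kappa^2=\frac{\Lambda-k+1}{uv^2}=q\,\frac{2kv-k+1+(q-1)uv^2}{v^2(k+qu)}.\qedhere
\]
\end{proof}

Since $(u,v)\to(1,1)$, the blow-downs of $g_X$ converge smoothly to $g_C$ on annuli. If $e$ is tangent to $S^k$ and $e'$ to $N$, then $e\wedge e'$ and $\partial_r\wedge e$ are eigenvectors of the curvature operator, with eigenvalues $-A'B'/(AB)$ and $-A''/A$. At some point both are non-zero, and these two-forms generate $\mathfrak{so}(n)$. This proves the claim about the holonomy. The first eigenvalue is also non-zero on the cone, so no open subset of the cone has a parallel spinor.

Let
\[
Y=(-\tfrac1{10},\infty)\times N,\qquad g_Y=e^{2s}(\kappa^2ds^2+g_N),\qquad m=e^{-s},
\]
and let $f$ be the unit vector in the direction of $\partial_s$. We call a map from $Y$ to a normed space \emph{controlled} if it is bounded by $C$ together with four derivatives with respect to $ds^2+g_N$.

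By (\ref{uvk}), $X$ is the hypersurface $\{|x|^2=(k-1)ue^{2s}\}$ in $\R^{k+1}\times Y$. Put $\theta=x/|x|$. Then $\partial_r=\cos\alpha\,\theta+\sin\alpha\,f$ and the unit normal is $e_0=\cos\alpha\,f-\sin\alpha\,\theta$, where
\[
\tan^2\alpha=\frac{\kappa^2uv^2}{k-1}\leq\frac Ck .
\]
The eigenvalues of $\nabla e_0$ along $S^k$, $N$ and $\partial_r$ are
\[
\lambda_\theta=-\frac{\sin\alpha}A=-\frac{m\kappa v\cos\alpha}{k-1},\qquad\lambda_N=\frac{m\cos\alpha}\kappa,\qquad\lambda_r=-\alpha'=\lambda_\theta+uv\,\partial_s\lambda_\theta .
\]
We also put
\[
\hat\lambda=\frac{\lambda_r-\lambda_\theta}{\sin^2\alpha}=\frac{(k-1)\partial_s\lambda_\theta}{\kappa^2v\cos^2\alpha}.
\]
These formulas define $\cos\alpha$, $k\lambda_\theta/m$, $\lambda_N/m$ and $\hat\lambda/m$ as controlled functions on all of $Y$. Let $\lambda_1,\dots,\lambda_n$ be the principal curvatures. By the Gauss equation the Ricci curvature along $S^k$ is $\lambda_\theta(\sum_j\lambda_j-\lambda_\theta)$. Hence
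\begin{equation}\label{trace}
\sum_j\lambda_j=\lambda_\theta .
\end{equation}

There is an isometric immersion $\iota$ of $N$ into a unit sphere $S^{K-2}$: apply Nash's theorem \cite{Nash} and wrap Euclidean space around a Clifford torus. Since $q\geq2$, we obtain an isometric immersion
\[
Y\to\R^K,\qquad(s,y)\mapsto(z(s),e^s\iota(y)),\qquad z'(s)=e^s\sqrt{\kappa^2-1}.
\]
The number $K$ does not depend on $k$. Denote the first coordinate vector by $e_z$. On $X$ we have $\Delta s=m^2$ by (\ref{ode}), and $|\nabla s|=m\sin\alpha/\kappa$. Therefore, on $X$,
\begin{equation}\label{z}
|\nabla s|\leq\frac{Cm}{\sqrt k},\qquad|\nabla z|\leq\frac C{\sqrt k},\qquad\Delta z\geq\frac m2 .
\end{equation}

\subsection{The Dirac operator}
Let $V$ be a real Hilbert space on which $\Cl_n$ acts, with vectors acting symmetrically. By a \emph{spinor} on a spin $n$-manifold $M$ we mean a section of the associated bundle with fiber $V$. Equivalently, it is an equivariant $V$-valued function of the spin frame. We write $e_1,\dots,e_n$ both for the generators of $\Cl_n$ and for the frame vectors, and put $D=\sum_je_j\nabla_j$. The Lichnerowicz formula says
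\begin{equation}\label{lich}
|\nabla\Psi|^2-|D\Psi|^2+\tfrac14R|\Psi|^2=\sum_j\nabla_j\ip{\nabla_j\Psi-e_jD\Psi}{\Psi}.
\end{equation}
On the boundary $\Sigma$ we have $\nabla_\nu-\nu D=\cD-\frac12H$. Here $\cD=-\sum_i\nu e_i\nabla^\Sigma_i$ is symmetric and depends only on the metric and the spin structure of $\Sigma$. So for compact $M$ and $\Psi\in W^{1,2}$,
\begin{equation}\label{lichint}
\int_M|\nabla\Psi|^2-|D\Psi|^2+\tfrac14R|\Psi|^2=\int_\Sigma\ip{\cD\Psi}\Psi-\tfrac12H|\Psi|^2 .
\end{equation}
The first boundary term is understood as the pairing of $H^{-1/2}$ with $H^{1/2}$.

\section{The model spinor and its calibration}\label{model}
Fix an orientation and a spin structure on $N$. There are finitely many choices, so our constants can be taken to work for all of them.

\subsection{The model spinor}
Choose smooth functions $\chi_a$ on $\R\times N$, indexed by pairs $a=(l,\beta)$ with $l\in\Z$ and $\beta$ in a finite set, such that
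\begin{enumerate}
\item $\chi_{(l,\beta)}(s,y)=\chi_{(0,\beta)}(s-l,y)$ and $\sum_a\chi_a^2=1$,
\item $\chi_{(0,\beta)}$ has compact support in $(-1,1)\times U_\beta$, where $U_\beta\subset N$ is a ball,
\item the map $(\chi_a^2)_a$ embeds $\R\times N$ in $\ell^2$.
\end{enumerate}
To achieve (3), start with a periodic partition of unity by squares, subordinate to coordinate balls. Then multiply each member by the barycentric coordinates of a simplex that contains its ball. By periodicity, the image in (3) has a tubular neighborhood of uniform size, on which the nearest point projection has bounded derivatives.

Let $\Cl$ be the Clifford algebra of $\R^{k+1}\oplus\R^K$. Let $V$ be the space of square summable families $\Psi=(\Psi_a)$ in $\Cl$, indexed by the pairs $a=(l,\beta)$ with $l\geq-1$. Fix a subspace $\R^{q+1}\subset\R^K$ and an orthonormal basis $e_0,\dots,e_n$ of $\R^{k+1}\oplus\R^{q+1}$. Then $\Cl_n\subset\Cl_{n+1}\subset\Cl$ act on $V$ from the left. Right multiplication by a fixed vector of $\R^{k+1}\oplus\R^K$ commutes with this action, so it is a parallel operator on the spinors of any spin manifold.

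Over $(-\frac1{10},\infty)\times U_\beta$ choose an oriented orthonormal normal frame of $Y$ in $\R^K$. We take it to consist of a normal frame of $\iota$ in $S^{K-2}$ and one vector in the plane spanned by $e_z$ and $\iota$. It completes each oriented frame of $Y$ to an element of $SO(K)$. This assignment lifts to an equivariant map $\varsigma_\beta$ from spin frames to $\Spin(K)\subset\Cl$. In product frames of $\R^{k+1}\times Y$ put
\[
\Upsilon=(\chi_a\,\varsigma_\beta^{-1})_a\in V,
\]
and extend $\Upsilon$ equivariantly to all spin frames of $\R^{k+1}\times Y$. Restricting to frames along $X$ in which $e_0$ is the normal, we obtain a spinor $\Psi_0$ on $X$. Put
\[
P_j=\nabla_j\Psi_0,\qquad Q_j=P_j-e_jD\Psi_0=-\sum_{i\neq j}e_je_iP_i .
\]
Unless stated otherwise, $i$ and $j$ range from $1$ to $n$.

\begin{lem}\label{modellemma}
The spinor $\Psi_0$ has the following properties.
\begin{enumerate}[(i)]
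\item $|\gamma\Psi_0|=|\gamma|$ for $\gamma\in\Cl_{n+1}$.
\item $\ip{e_j\Psi_{0,a}}{\Psi_{0,a}\xi}=\chi_a^2\ip{e_j}\xi$ for $0\leq j\leq n$ and $\xi\in\R^{k+1}\oplus\R^K$. If $\xi$ is tangent to $\R^{k+1}\times Y$, then $\Psi_0\xi=\sum_{j=0}^n\ip\xi{e_j}e_j\Psi_0$.
\item For each point of $Y$ there are skew operators $\sA(\xi)$ on $V$, linear in $\xi\in\R^K$ and commuting with $\Cl_{n+1}$, such that $\sA/m$ is controlled in operator norm and $\sA(\xi)\Psi_0\perp\Cl_{n+1}\Psi_0$. In a principal frame
\begin{equation}\label{P}
P_j=\sA(E_j)\Psi_0-\tfrac12\lambda_je_je_0\Psi_0 ,
\end{equation}
where $E_j$ is the $\R^K$-component of the frame vector $e_j$.
\item $P_j$ and $Q_j$ are orthogonal to $\Cl_n\Psi_0$, and $\ip{Q_j}{P_i}=0$ for all $i,j$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i) and (ii) hold because elements of the spin group act isometrically, and conjugation by $\varsigma_\beta$ takes the generators to the frame vectors.

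The form $\varsigma_\beta^{-1}d\varsigma_\beta$ is the connection form of $\R^K$ in the adapted frame. Its $\mathfrak{spin}(q+1)$ part is the connection form of $Y$. Hence the covariant derivative of $\varsigma_\beta^{-1}$ is $\gamma\varsigma_\beta^{-1}$, where every monomial of $\gamma$ contains a generator orthogonal to $\R^{k+1}\oplus\R^{q+1}$. As $\sum_a\chi_ad\chi_a=0$, we get $\nabla\Upsilon\perp\Cl_{n+1}\Upsilon$.

Let $\Pi$ be the orthogonal projection of $V$ onto $\Cl_{n+1}\Upsilon$. It depends only on the point of $Y$ and commutes with $\Cl_{n+1}$. We have $\Pi=\mathsf U\mathsf U^*$ with $\mathsf U\gamma=\gamma\Upsilon$. Locally $\mathsf U$ consists of a bounded number of right multiplications by elements of the fixed algebra $\Cl_K$. So five derivatives of $\Pi$ with respect to $ds^2+g_N$ are bounded by $C$. Put $\sA(\xi)=[\partial_{\xi'}\Pi,\Pi]$, where $\xi'$ is the projection of $\xi$ to $TY$. Differentiating $\Pi\Upsilon=\Upsilon$ and using $\Pi\nabla\Upsilon=0$ gives $\sA(\xi)\Upsilon=\nabla_{\xi'}\Upsilon$. Now (\ref{P}) is the spinorial Gauss formula, and (iii) follows.

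The first claim of (iv) follows from (i) and (iii). For the second, work in a frame which is parallel at the given point. For $i\neq j$, differentiate the identity $\ip{e_je_i\Psi_0}{\nabla_\xi\Psi_0}=0$ along $e_i$, and the identity $\ip{e_je_i\Psi_0}{P_i}=0$ along $\xi$. Subtracting, and using that $e_je_i$ is skew, we find
\[
2\ip{e_je_iP_i}{\nabla_\xi\Psi_0}=-\ip{e_je_i\Psi_0}{R(e_i,\xi)\Psi_0}=\pm\tfrac12Rm(e_i,\xi,e_j,e_i).
\]
The last step uses (i), and the sign depends only on the convention for $Rm$. The sum over $i\neq j$ vanishes because $Ric=0$.
\end{proof}

By (\ref{P}) and (\ref{trace}),
\begin{equation}\label{DPsi0}
D\Psi_0=\sum_ie_i\sA(E_i)\Psi_0-\tfrac12\lambda_\theta e_0\Psi_0 .
\end{equation}
In a frame adapted to (\ref{bohm}), at most $q+1$ of the $E_i$ are non-zero. Hence
\begin{equation}\label{size}
|\nabla\Psi_0|+|D\Psi_0|\leq Cm .
\end{equation}

\subsection{The calibration}
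Let $\cM_1\subset V$ be the set of values of $\Psi_0$ in all spin frames of $X$, and put
\[
\cM=[0,\infty)\cdot\cM_1,\qquad d(\Psi)=\frac{\dist(\Psi,\cM)}{|\Psi|},\qquad\cU=\{\Psi\neq0:\sqrt k\,d(\Psi)<4L\}.
\]
Values of $\Psi_0$ at points whose $s$-coordinates differ by more than $2$ are orthogonal. So by compactness every $\Psi\in\cU$ has a nearest point $\Psi'\in\cM$. It need not be unique. The segment from $\Psi$ to $\Psi'$ lies in $\cU$.

For $\Psi\in\cU$, project the vector $(|\Psi_a|^2/|\Psi|^2)_a$ to the image of $(\chi_a^2)_a$. This defines a $\Spin(n)$-invariant map
\[
F:\cU\to Y,
\]
whose derivatives of order at most three are bounded by $C$ at unit vectors. The composition $F\circ\Psi_0$ is the projection $X\to Y$. Through $F$ we regard $s$, $m$, $\sA$, $f$, $\lambda_\theta$ and so on as functions on $\cU$. Along the segment from $\Psi$ to $\Psi'$ the function $s$ varies by at most $Cd(\Psi)$.

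We write $\grad$ for the gradient in $V$. For $T=(T_j)\in V^n$ we use the norm $|T|^2=\sum_j|T_j|^2$.

\begin{lem}\label{calibration}
There are $\Spin(n)$-equivariant $C^2$ maps $Z:\cU\to\R^n$, $T:\cU\to V^n$ and $\sigma:\cU\to V$, homogeneous of degrees $2$, $1$ and $1$, with the following properties.
\begin{enumerate}[(i)]
\item $\grad Z_j=2(T_j-e_j\sigma)$.
\item $Z(\Psi_0)=0$, $T(\Psi_0)=\nabla\Psi_0$ and $\sigma(\Psi_0)=D\Psi_0$.
\item The first derivatives of $T$ and $\sigma$ are bounded by $C_Lm$, and
\[
|T|+|\sigma|\leq Cm|\Psi|,\qquad|Z|\leq Cmd|\Psi|^2 .
\]
\item The function $W=|\sigma|^2-|T|^2$ satisfies $|W|\leq C_L\sqrt k\,m^2d^2|\Psi|^2$.
\end{enumerate}
Moreover, (\ref{idea}) holds for every spinor with values in $\cU$ on any spin $n$-manifold.
\end{lem}

\begin{proof}
For $0\leq j\leq n$ define $E_j:\cU\to\R^K$ by
\[
\ip{E_j}\xi=\frac{\ip{e_j\Psi}{\Psi\xi}}{|\Psi|^2}.
\]
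At $\Psi_0$ this agrees with the notation of lemma \ref{modellemma}, and $E_0=\cos\alpha\,f$ there. Let $\pi_N$ be the projection of $\R^K$ onto the tangent space of the factor $N$ at $F(\Psi)$. We put
\begin{align*}
b&=\tfrac12(\lambda_N-\lambda_\theta)\pi_NE_0+\tfrac12\hat\lambda\big(\ip{E_0}f-\cos\alpha\big)f\in\R^K,\\
Z_j&=-\sum_{i\neq j}\ip{e_je_i\sA(E_i)\Psi}\Psi+\ip{e_j\Psi}{\Psi b},\\
\sigma&=\sum_ie_i\sA(E_i)\Psi-\Psi b-\tfrac12\lambda_\theta e_0\Psi ,
\end{align*}
and define $T$ by (i). Then $\dv Z(\Psi)=2\ip T{\nabla\Psi}-2\ip\sigma{D\Psi}$, which is equivalent to (\ref{idea}).

\emph{Proof of (ii).} At $\Psi_0$ we have $b=0$, and $\ip{e_je_i\sA(\xi)\Psi_0}{\Psi_0}=0$ for every $\xi$. Thus $Z=0$ there, and $\sigma=D\Psi_0$ by (\ref{DPsi0}). It remains to show that
\begin{equation}\label{gradZ}
\grad Z_j(\Psi_0)=2Q_j=-2\sum_{i\neq j}e_je_i\sA(E_i)\Psi_0+(\lambda_\theta-\lambda_j)e_je_0\Psi_0 .
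\end{equation}
The second equality follows from (\ref{P}) and (\ref{trace}). By continuity we may assume $r>0$, and we use a frame adapted to (\ref{bohm}).

Write $Z(\Psi)=\hat Z(\Psi,F(\Psi))$, and first hold the second argument fixed. The operators $e_je_i\sA(\xi)$ are symmetric, and their quadratic forms vanish at $\Psi_0$. So the first term of $Z_j$ contributes the first term on the right of (\ref{gradZ}). The second term of $Z_j$ is $|\Psi|^2\ip{E_j}b$, and only the variation of $b$ matters. If $\xi\in TY$ has $TX$-component $\xi^T$, then lemma \ref{modellemma}(ii) gives
\[
\grad\ip{E_0}\xi=2e_0\Psi_0\xi-2\ip{e_0}\xi\Psi_0=-2\xi^Te_0\Psi_0 .
\]
For $e_j$ tangent to $S^k$ we have $E_j=0$. For $e_j$ tangent to $N$ we have $E_j=e_j$. For $e_j=\partial_r$ we have $E_j=\sin\alpha\,f$ and $f^T=\sin\alpha\,e_j$. In each case we obtain the contribution $(\lambda_\theta-\lambda_j)e_je_0\Psi_0$.

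Now differentiate $Z_j(\Psi_0)=0$ along $e_i$. This gives
\[
2\ip{Q_j}{P_i}+\partial_F\hat Z_j(E_i)=0 .
\]
The first term vanishes by lemma \ref{modellemma}(iv), and the $E_i$ span $TY$. Hence $\partial_F\hat Z_j=0$, which proves (\ref{gradZ}).

\emph{Proof of (iii).} Let $|\Psi|=1$. We denote components in $\R^K$ by an index $\mu$. Put $\Omega^\mu_{ji}=\ip{e_je_i\sA_\mu\Psi}\Psi$ for $i\neq j$, and $\Omega^\mu_{jj}=0$. Then
\begin{align*}
T_j&=\sA(E_j)\Psi-\tfrac12\lambda_\theta e_je_0\Psi+\tfrac12|\Psi|^2\sum_\mu E_j^\mu\grad b^\mu\\
&\qquad-\tfrac12\sum_{i,\mu}\big(\Omega^\mu_{ji}\grad E_i^\mu+E_i^\mu\grad_F\Omega^\mu_{ji}\big),
\end{align*}
where $\grad_F$ is the part of the gradient that comes from the dependence of $\sA$ on $F$.

The component of $E^\mu=(E^\mu_j)_j$ along any unit vector is the Rayleigh quotient of an operator of norm one. So $E^\mu$ is bounded by $C$ together with three derivatives, as a vector valued map. The sum $\sum_ie_i\sA(E_i)$ has only $K$ terms $(\sum_iE^\mu_ie_i)\sA_\mu$, and $\sqrt n\lambda_\theta/m$ is controlled. Consequently $\sigma$ and the first line of $T$ are bounded by $Cm$ together with two derivatives.

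For the second line we need the Hilbert--Schmidt norm of $\Omega^\mu$. We estimate it by pairing with two-forms $\gamma$. By lemma \ref{modellemma}(i),
\[
|\gamma\Psi|\leq|\gamma\Psi'|+\sqrt n\,|\gamma|\,d\leq C_L|\gamma| .
\]
Consider a term in a derivative of $\ip{\gamma\sA_\mu\Psi}\Psi$, and recall that $\gamma$ is skew and commutes with $\sA$ and its derivatives. If one of the two explicit factors $\Psi$ is not differentiated, the term is bounded by $C_Lm|\gamma|$. Otherwise it is bounded by $C\sqrt n\,m|\gamma|$. The same holds with $\partial_F\sA$ in place of $\sA$. Thus the first derivatives of $T$ and $\sigma$ are bounded by $C_Lm$, and their second derivatives by $C_L\sqrt k\,m$.

By (ii) and (\ref{size}) we now get $|T|+|\sigma|\leq(C+C_Ld)m$, and $C_Ld\leq1$ for large $k$. By (i), the gradient of the component of $Z$ along any unit vector is then at most $Cm$. Since $Z(\Psi')=0$, the bound on $Z$ follows.

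\emph{Proof of (iv).} We have $W(\Psi_0)=-\sum_j\ip{Q_j}{P_j}=0$. Let $\zeta$ be a compactly supported spinor on $X$, and apply (\ref{idea}) to $\Psi_0+t\zeta$. Both $Z$ and the vector field in (\ref{lich}) vanish outside the support of $\zeta$. As $R=0$ and the two squares in (\ref{idea}) are $O(t^2)$, we obtain
\[
\int_XW(\Psi_0+t\zeta)=O(t^2).
\]
Hence $\grad W=0$ on $\cM\setminus\{0\}$. The second derivatives of $W$ are bounded by $C_L\sqrt k\,m^2$, so Taylor's theorem at $\Psi'$ gives (iv).
\end{proof}

By (ii), $T_j(\Psi')$ is the velocity of a curve in $\cM$ through $\Psi'$, and it is orthogonal to $\Psi'$. Let $\Psi$ be a $W^{1,2}$ spinor on any spin manifold. Comparing $\Psi$ with this curve, we see that $|\nabla_j\dist(\Psi,\cM)|\leq|\nabla_j\Psi-T_j(\Psi')|$. Together with (iii), this gives
\begin{equation}\label{gradd}
\big|\nabla|\Psi|\big|+|\Psi||\nabla d|\leq C|\nabla\Psi-T|+C_Lmd|\Psi|
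\end{equation}
almost everywhere on $\{\Psi\in\cU\}$. The left hand side is also always at most $C|\nabla\Psi|$.

The following lemma will settle the equality cases.

\begin{lem}\label{isometry}
Let $\Psi$ be a $W^{1,2}_{loc}$ spinor on $M$ with values in $\cM_1$ and $\nabla\Psi=T(\Psi)$. Then there is a local isometry $M\to X$ with the following property. If the value of $\Psi$ in a spin frame of $M$ equals the value of $\Psi_0$ in a spin frame of $X$, then the first orthonormal frame is mapped to the second.
\end{lem}

\begin{proof}
The $\R^{k+1}$-component of the normal $e_0$ is $\lambda_\theta x$. By lemma \ref{modellemma}(ii),
\[
\ip x\xi=\lambda_\theta^{-1}\ip{e_0\Psi_0}{\Psi_0\xi}\qquad\text{for }\xi\in\R^{k+1}.
\]
This formula and the $N$-component of $F$ define an invariant $C^1$ map $\pi:\cU\to X$ with $\pi\circ\Psi_0=\mathrm{id}$. Hence $d\pi(T_j(\Psi_0))=e_j$. The equation for $\Psi$ shows that it is Lipschitz, and then $C^1$. So $\pi\circ\Psi$ is the required map.
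\end{proof}

\section{A non-linear Dirac equation}\label{dirac}
Define cut-off functions on $V\setminus\{0\}$ by
\[
\vartheta_1=\eta\big(\sqrt k\,d/L\big),\qquad\vartheta_2=\eta\big(\sqrt k\,d/(2L)\big).
\]
Expressions containing one of them as a factor are extended by zero outside $\cU$. For a spinor $\Psi$ put
\[
\cE(\Psi)=|\nabla\Psi-\vartheta_1T|^2+\vartheta_1m^2d^2|\Psi|^2+\big|\nabla|\Psi|\big|^2 .
\]

In this section $(M,g)$ is a compact connected spin manifold whose boundary $\Sigma$ is isometric to $\Sigma_\rho$. Since $S^k$ is simply connected, we can choose the orientation and spin structure of $N$ so that $X_\rho$ and $M$ induce the same ones on $\Sigma$. We may then regard $\Psi_0|_\Sigma$ as a spinor of $M$ along $\Sigma$. Our goal is the following estimate, which involves no curvature assumption.

\begin{thm}\label{main}
There are $L$, $k_0$ and $c>0$, depending only on $N$, such that for $k\geq k_0$ every such $M$ carries a spinor $\Psi\in W^{1,2}$ with
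\begin{equation}\label{mainineq}
\int_M\Big(c\,\cE(\Psi)+R|\Psi|^2\Big)+\int_\Sigma\Big(2(H-H_0)|\Psi|^2+H_0|\Psi-\Psi_0|^2\Big)\leq0 .
\end{equation}
\end{thm}

\subsection{Existence of a solution}
For $a=(l,\beta)$ define $S_a=\eta(|l-s|/2)$ on $\cU$, and put
\[
\cN(\Psi)_a=\vartheta_2S_a\sigma_a .
\]
The map $\cN:V\to V$ is equivariant and Lipschitz, and
\begin{equation}\label{Nbound}
|\cN|\leq C\vartheta_2m|\Psi|,\qquad|\cN_a|\leq Ce^{-l}|\Psi| .
\end{equation}
The supports of the $\chi_a$ show that, for $\Psi\in\cU$,
\begin{equation}\label{support}
\Psi'_a=0\quad\text{and}\quad\sigma_a(\Psi')=0\qquad\text{whenever }|l-s(\Psi)|\geq2 .
\end{equation}
Therefore
\begin{equation}\label{Nsigma}
|\cN-\sigma|\leq C_Lmd|\Psi|\qquad\text{if }\sqrt k\,d\leq2L .
\end{equation}

To a spinor $\Psi$ we associate the vector fields
\[
J^a_j=e^{-l}\ip{e_j\Psi_a}{\Psi_ae_z},\qquad J=\sum_aJ^a,\qquad J'=\sum_aS_aJ^a ,
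\]
where $J'$ is defined on $\{\Psi\in\cU\}$. Note that $\dv J^a=2e^{-l}\ip{D\Psi_a}{\Psi_ae_z}$.

\begin{lem}\label{current}
On $\cU$ we have $|J'|\leq Cm(k^{-1/2}+d)|\Psi|^2$. If $D\Psi=t\cN(\Psi)$ with $t\geq0$, then
\[
\dv J\geq c\,t\,\vartheta_2m^2|\Psi|^2 .
\]
\end{lem}

\begin{proof}
By lemma \ref{modellemma}(ii), for the model spinor $J=\bar m\nabla z$ with $\bar m=\sum_ae^{-l}\chi_a^2$. This function is comparable to $m$, and $|\partial_s\bar m|\leq Cm$. Since $\nabla z$ is parallel to $\nabla s$, (\ref{z}) gives $|J|\leq Cmk^{-1/2}$ and $\dv J\geq cm^2$ on $X$.

Now let $\Psi\in\cU$, and let $\mathsf O$ be the operator $(\Phi_a)\mapsto(e^{-l}S_a(\Psi)\Phi_ae_z)$. Its norm is at most $Cm$. We have $J'_j=\ip{e_j\Psi}{\mathsf O\Psi}$ and $\dv J=2t\vartheta_2\ip{\sigma(\Psi)}{\mathsf O\Psi}$. Keep $\mathsf O$ fixed and replace $\Psi$ by $\Psi'$. This changes the vector $J'$ by at most $Cmd|\Psi|^2$, and it changes $\ip\sigma{\mathsf O\Psi}$ by at most $C_Lm^2d|\Psi|^2$. By (\ref{support}) the resulting expressions are those of the model, multiplied by $|\Psi'|^2$. The lemma follows for large $k$.
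\end{proof}

Along $\Sigma$ let $\Pi_\pm\Psi=\frac12(\Psi\pm\nu\Psi e_z)$. These orthogonal projections give a chiral boundary condition as in \cite{GHHP}. They satisfy $\cD\Pi_\pm=\Pi_\mp\cD$, and
\begin{equation}\label{flux}
J^a_\nu=e^{-l}\big(|\Pi_+\Psi_a|^2-|\Pi_-\Psi_a|^2\big).
\end{equation}

\begin{lem}\label{existence}
There is a spinor $\Psi\in W^{1,2}$ with
\begin{equation}\label{bvp}
D\Psi=\cN(\Psi)\ \text{ on }M,\qquad\Pi_+(\Psi-\Psi_0)=0\ \text{ on }\Sigma .
\end{equation}
\end{lem}

\begin{proof}
First consider a single component, that is, spinors with fiber $\Cl$. Since $\cD$ interchanges the images of $\Pi_\pm$, the condition $\Pi_+\zeta=0$ is elliptic for $D$ \cite{BB}. Its adjoint condition is $\Pi_-\zeta=0$. Suppose $D\zeta=0$ and one of these conditions holds. By (\ref{flux}) and the divergence theorem $\zeta$ vanishes on $\Sigma$, so $\zeta=0$ by unique continuation. Hence $D$ is an isomorphism from $\{\zeta\in W^{1,2}:\Pi_+\zeta=0\}$ to $L^2$. Summing over the components, the same holds with fiber $V$.

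For $\Phi\in L^2$ let $G\Phi$ be the solution of $D\Psi=\Phi$ with the boundary condition in (\ref{bvp}). The map $\Phi\mapsto\cN(G\Phi)$ is continuous on $L^2$, and it takes bounded sets to bounded sets of $W^{1,2}$. It is compact by Rellich's theorem and the second bound in (\ref{Nbound}). Suppose $\Phi=t\cN(\Psi)$ with $\Psi=G\Phi$ and $0\leq t\leq1$. Then (\ref{Nbound}), lemma \ref{current} and (\ref{flux}) give
\[
\int_M|\Phi|^2\leq C\int_M\dv J\leq C\int_\Sigma|\Pi_+\Psi_0|^2 .
\]
Schaefer's fixed point theorem now yields a solution.
\end{proof}

\subsection{Interior and boundary estimates}
Let $\Psi$ solve (\ref{bvp}). We introduce the logarithmic Hardy weight
\[
\omega=\log\big(1+\min(\sqrt k\,d,2L)\big),\qquad\omega_L=\log(1+2L),
\]
and the vector field
\[
\tilde J=\omega_L^2J-(\omega_L^2-\omega^2)J' .
\]
The second term vanishes for $\sqrt k\,d\geq2L$. As functions on $V$, both $\tilde J$ and $\vartheta_1Z$ are homogeneous of degree two and Lipschitz on the unit ball. So they define vector fields of class $W^{1,1}$ on $M$.

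\begin{lem}\label{interior}
If $\epsilon_0>0$ is small in terms of $N$, if $L$ is large in terms of $N$ and $\epsilon_0$, and if $k$ is large, then almost everywhere
\[
\mathcal I:=|\nabla\Psi|^2-|D\Psi|^2-\dv(\vartheta_1Z-\epsilon_0\tilde J)\geq C_L^{-1}\cE(\Psi).
\]
\end{lem}

\begin{proof}
All terms vanish almost everywhere on $\{\Psi=0\}$. We begin with a bound on the set $\{\sqrt k\,d\leq2L\}$, where
\[
\dv\tilde J=\omega^2\dv J+2\omega\ip{\nabla\omega}{J'}+(\omega_L^2-\omega^2)\dv(J-J').
\]
We have $|\nabla\omega|\leq|\nabla d|/(k^{-1/2}+d)$. By lemma \ref{current}, the second term is therefore at most $C\omega m|\Psi|^2|\nabla d|$ in absolute value. Only indices with $2\leq|l-s|\leq4$ contribute to
\[
\dv(J-J')=\sum_a\Big((1-S_a)\dv J^a-\ip{\nabla S_a}{J^a}\Big).
\]
For these indices $e^{-l}\leq Cm$, and (\ref{support}) gives $|\Psi_a|\leq d|\Psi|$ and $|\sigma_a|\leq C_Lmd|\Psi|$. Also $|\nabla S_a|\leq C|\nabla\Psi|/|\Psi|$. By lemma \ref{current} and Young's inequality,
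\begin{equation}\label{hardy}
\dv\tilde J\geq c\,\omega^2m^2|\Psi|^2-C|\Psi|^2|\nabla d|^2-C_Ld^2\big(m^2|\Psi|^2+|\nabla\Psi|^2\big).
\end{equation}
We now distinguish three regions.

Suppose $\sqrt k\,d\leq L$. Then $\vartheta_1=1$. From (\ref{idea}), (\ref{Nsigma}), lemma \ref{calibration}, (\ref{gradd}) and (\ref{hardy}) we get
\[
\mathcal I\geq(1-C\epsilon_0-C_Ld^2)|\nabla\Psi-T|^2+\big(c\,\epsilon_0\omega^2-C_L\sqrt k\,d^2\big)m^2|\Psi|^2 .
\]
Here $\omega^2\geq kd^2/C_L$. So for small $\epsilon_0$ and large $k$,
\[
\mathcal I\geq\tfrac12|\nabla\Psi-T|^2+m^2d^2|\Psi|^2 .
\]
By (\ref{gradd}) this proves the claim in this region.

Suppose $L<\sqrt k\,d\leq2L$. Then $d\,|\nabla\vartheta_1|\leq C|\nabla d|$. Lemma \ref{calibration} gives
\[
|D\Psi|^2+|\dv(\vartheta_1Z)|\leq Cm|\Psi||\nabla\Psi|+Cm^2|\Psi|^2 ,
\]
with $C$ independent of $L$. Since $\omega\geq\log L$, (\ref{hardy}) yields
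\[
\mathcal I\geq\tfrac12|\nabla\Psi|^2+\big(c\,\epsilon_0\log^2L-C\big)m^2|\Psi|^2 .
\]
For large $L$ the right hand side is at least $c\,\cE(\Psi)$.

Suppose $\sqrt k\,d>2L$. Then $\vartheta_1=0$ and $\tilde J=\omega_L^2J$. By (\ref{Nbound}) and lemma \ref{current}, for large $L$,
\[
\mathcal I\geq|\nabla\Psi|^2+\big(c\,\epsilon_0\omega_L^2-C\big)\vartheta_2m^2|\Psi|^2\geq|\nabla\Psi|^2\geq\tfrac12\cE(\Psi).\qedhere
\]
\end{proof}

\begin{lem}\label{boundary}
Let $\zeta=\Psi-\Psi_0$ on $\Sigma$. If $\epsilon_0$, $L$ and $k$ are chosen in the same order as in lemma \ref{interior}, then
\[
2\ip{Q_\nu}\zeta-\vartheta_1Z_\nu+\epsilon_0\tilde J_\nu\leq\tfrac14H_0|\zeta|^2 .
\]
\end{lem}

\begin{proof}
Let $s_0$ and $m_0$ be the values of $s$ and $m$ on $\Sigma_\rho\subset X$. By (\ref{uvk}),
\begin{equation}\label{Hbig}
H_0\geq\frac{k\cos\alpha}A\geq\tfrac12\sqrt k\,m_0 .
\end{equation}
Since $\cM$ is a cone and $|\Psi_0|=1$, we have $d(\Psi)\leq|\zeta|$.

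We claim that if $\Psi\in\cU$ at a boundary point, then $|\Psi|\leq2$ and $|s(\Psi)-s_0|<1$. By lemma \ref{modellemma}(ii) and (\ref{z}), every $\Phi\in\cM$ satisfies $2|\Pi_+\Phi_a|^2=(1+O(k^{-1/2}))|\Phi_a|^2$. Apply this to $\Psi'$ and $\Psi_0$, and use $\Pi_+\Psi=\Pi_+\Psi_0$. We obtain
\[
\sum_a\big||\Psi_a|^2-|\Psi_{0,a}|^2\big|\leq C_Lk^{-1/2}(1+|\Psi|^2).
\]
For large $k$ the claim follows from this and the definition of $F$.

If $|\zeta|\leq L/\sqrt k$, then $\vartheta_1=1$, and (\ref{gradZ}) and Taylor's theorem give
\[
|2\ip{Q_\nu}\zeta-Z_\nu|\leq C_Lm_0|\zeta|^2 .
\]
If $|\zeta|>L/\sqrt k$, then (\ref{size}), lemma \ref{calibration}(iii) and the claim give
\[
|2\ip{Q_\nu}\zeta|+|\vartheta_1Z_\nu|\leq Cm_0|\zeta|\leq\frac CL\sqrt k\,m_0|\zeta|^2 .
\]

Finally, $\tilde J$ is a combination of the $J^a$ with non-negative coefficients. If $\Psi_{0,a}=0$, then $J^a_\nu\leq0$ by (\ref{flux}). If $\Psi_{0,a}\neq0$, then $|l-s_0|<1$, and by the claim the coefficient of $J^a$ is $\omega^2$. There are at most $C$ such indices. For each of them (\ref{flux}) and $\Pi_+\zeta=0$ give
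\[
J^a_\nu(\Psi)\leq J^a_\nu(\Psi_0)+2e^{-l}|\zeta|\leq Cm_0\big(k^{-1/2}+|\zeta|\big).
\]
As $(1+x)\log^2(1+x)\leq Cx^2$ for $x\geq0$, it follows that
\[
\tilde J_\nu\leq Cm_0\big(k^{-1/2}+|\zeta|\big)\log^2\big(1+\sqrt k|\zeta|\big)\leq C\sqrt k\,m_0|\zeta|^2 .
\]
By (\ref{Hbig}), the quantity to be estimated is at most $(C_Lk^{-1/2}+C/L+C\epsilon_0)H_0|\zeta|^2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Fix $\epsilon_0$, then $L$, then $k_0$ so that all of the above holds. On $\Sigma$ we have $(\cD-\frac12H_0)\Psi_0=Q_\nu$, which is orthogonal to $\Psi_0$. Also $\int_\Sigma\ip{\cD\zeta}\zeta=0$, because $\Pi_+\zeta=0$. Hence (\ref{lichint}) becomes
\[
\int_M|\nabla\Psi|^2-|D\Psi|^2+\tfrac14R|\Psi|^2=\int_\Sigma2\ip{Q_\nu}\zeta-\tfrac12H_0|\zeta|^2-\tfrac12(H-H_0)|\Psi|^2 .
\]
Subtract the divergence theorem for $\vartheta_1Z-\epsilon_0\tilde J$, and apply lemmas \ref{interior} and \ref{boundary}. Multiplying by $4$ gives (\ref{mainineq}).
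\end{proof}

\section{Positive mass and scalar curvature rigidity}\label{final}
From now on $k\geq k_0$ is fixed, and constants may depend on $k$ and on $(M,g)$. For $w=|\Psi|$, theorem \ref{main} implies
\begin{equation}\label{scalar}
\int_M\big(c|\nabla w|^2+Rw^2\big)+\int_\Sigma\big(2(H-H_0)w^2+H_0(w-1)^2\big)\leq0 .
\end{equation}
This inequality is scale invariant, so it also applies when the boundary is that of a rescaled copy of $X_\rho$.

\subsection{The positive mass theorem}
\begin{proof}[Proof of theorem \ref{pmt}]
We first prove (i). Since $g_X$ is Ricci flat, for small $|h|$ we have
\[
R_{g_X+h}\,\mathrm{d}V_{g_X+h}=\big(\dv U[h]+O(|\nabla h|^2)\big)\,\mathrm{d}V_{g_X},
\]
where $U[h]=\dv h-d\tr h+O(|h||\nabla h|)$. By (\ref{decay}), the difference $\int\eta_\rho R_g\,\mathrm{d}V_g-\mass_\rho$ converges as $\rho\to\infty$. As $R_g\geq0$, the mass exists in $(-\infty,\infty]$.

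Let $M_\rho\subset M$ be the compact region bounded by $\{r=2\rho\}$, with the metric $g_\rho=\eta_\rho g+(1-\eta_\rho)g_X$. Its boundary is $\Sigma_{2\rho}$ and has $H=H_0$. Let $\Psi_\rho$ be given by theorem \ref{main}, and put
\[
w=|\Psi_\rho|,\qquad\cQ_\rho=\int_{M_\rho}\cE(\Psi_\rho)+\int_{\partial M_\rho}H_0(w-1)^2 .
\]
Then $c\cQ_\rho+\int R_{g_\rho}w^2\leq0$. Moreover
\begin{equation}\label{sobolev}
\norm{w-1}^2_{L^{2n/(n-2)}(M_\rho)}\leq C\cQ_\rho
\end{equation}
uniformly in $\rho$. Indeed, $H_0$ is comparable to $1/\rho$. So the Poincaré inequality on the annulus $\mathcal A_\rho=\{\rho\leq r\leq2\rho\}$ lets us extend $w-1$ to a compactly supported function on $M$ of energy at most $C\cQ_\rho$. Now (\ref{sobolev}) follows from the Sobolev inequality of $M$.

Put $\mathsf e=|\nabla h|+|h|/r$. The difference $R_{g_\rho}\mathrm{d}V_{g_\rho}-\eta_\rho R_g\mathrm{d}V_g$ is supported in $\mathcal A_\rho$, and there it equals
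\[
\Big(\dv\big(U[\eta_\rho h]-\eta_\rho U[h]\big)+\ip{\dv h-d\tr h}{d\eta_\rho}+O(\mathsf e^2)\Big)\,\mathrm{d}V_{g_X}.
\]
The vector field under the divergence is $O(\mathsf e)$ and is compactly supported in the interior of $\mathcal A_\rho$. Multiplying by $w^2$ and integrating by parts, we get
\[
\int R_{g_\rho}w^2\geq-\mass_\rho-C\int_{\mathcal A_\rho}\Big(\mathsf e\,w|\nabla w|+\mathsf e^2w^2+\mathsf e\,(w+1)\frac{|w-1|}\rho\Big).
\]
By (\ref{decay}), (\ref{sobolev}) and Hölder's inequality,
\[
\norm{\mathsf e\,(w+1)}_{L^2(\mathcal A_\rho)}\leq o(1)\big(1+\cQ_\rho^{1/2}\big),\qquad\rho^{-1}\norm{w-1}_{L^2(\mathcal A_\rho)}\leq C\cQ_\rho^{1/2}.
\]
So the error is $o(1)(1+\cQ_\rho)$, and we conclude that
\begin{equation}\label{massineq}
c\,\cQ_\rho\leq\mass_\rho+o(1).
\end{equation}
In particular $\mass(g)\geq0$.

Suppose now that $\mass(g)=0$. Then $\cE(\Psi_\rho)\to0$ in $L^1_{loc}$ and $|\Psi_\rho|\to1$ in $L^2_{loc}$. Since $|\vartheta_1T|\leq C|\Psi|$, the $\Psi_\rho$ are bounded in $W^{1,2}_{loc}$. Pass to a sequence with weak limit $\Psi$. We may assume that almost everywhere each component converges, $|\Psi_\rho|\to1$, and $\cE(\Psi_\rho)\to0$. Let $\mathcal G$ be the set of such points at which $(\vartheta_1m)(\Psi_\rho)$ does not tend to zero.

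At a point of $\mathcal G$, there is a subsequence along which $s(\Psi_\rho)$ is bounded and $d(\Psi_\rho)\to0$. So $\Psi\in\cM_1$ there. As the norms converge, the whole sequence converges strongly in $V$ at this point. Outside $\mathcal G$ we have $(\vartheta_1T)(\Psi_\rho)\to0$. It follows that $\nabla\Psi_\rho$ converges in $L^2_{loc}$, and that $\nabla\Psi$ equals $T(\Psi)$ on $\mathcal G$ and vanishes elsewhere.

We claim that $\mathcal G$ has positive measure. The manifold $M$ has no non-zero parallel spinor with fiber $\Cl$. Indeed, by (\ref{decay}) its rescaled annuli converge to an annulus of the cone in $C^0\cap W^{1,n}$, and such a spinor would converge to a parallel spinor there. Hence some large compact domain has no parallel spinor either. On this domain Rellich's theorem gives $\norm\Phi_{L^2}\leq C\norm{\nabla\Phi}_{L^2}$, first with fiber $\Cl$ and then, by summation, with fiber $V$. If $\mathcal G$ were a null set, this would contradict $|\Psi_\rho|\to1$.

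The function $\dist(\Psi,\cM_1)$ lies in $W^{1,2}_{loc}$ and vanishes on $\mathcal G$. Its gradient therefore vanishes almost everywhere on $\mathcal G$. It also vanishes outside $\mathcal G$, where $\nabla\Psi=0$. So $\Psi\in\cM_1$ almost everywhere. Then $\Psi_\rho\to\Psi$ strongly almost everywhere, and $\mathcal G$ has full measure. Lemma \ref{isometry} gives a local isometry $M\to X$. It is a covering because $M$ is complete, and it is finite because $\pi_1(N)$ is finite. The asymptotic volume ratios of $M$ and $X$ agree, so its degree is one.

For (ii), let $g^\delta$ be the metric $\delta^2g_X$, written in its own radial coordinate. We use $g_\rho=\eta_\rho g+(1-\eta_\rho)g^\delta$ and the inequality (\ref{scalar}), with $|\nabla w|^2$ in place of $\cE$. For fixed $\rho$, the metrics $g^\delta$ converge smoothly to $g_C$ on $\mathcal A_\rho$ as $\delta\to0$. If $\delta=\delta(\rho)$ is small enough, the additional error is $o(1)(1+\cQ_\rho)$. Thus (\ref{massineq}) holds as before.
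\end{proof}

\subsection{Total mean curvature}
We combine (\ref{scalar}) with the extension method of Shi and Tam \cite{ST}.

\begin{proof}[Proof of theorem \ref{shitam}]
Write $g_X=dr^2+\gamma_r$. The scalar curvature $R_r$ of $\gamma_r$ is a positive constant on $\Sigma_r$. The metric $\phi^2dr^2+\gamma_r$ is scalar flat if
\[
H_0\partial_r\phi=\phi^2\Delta_{\gamma_r}\phi+\tfrac12R_r(\phi-\phi^3).
\]
We solve this parabolic equation for $r\geq\rho$ with $\phi=H_0/H$ at $r=\rho$. Comparison with spatially constant solutions bounds $\phi$ above and away from zero, so the solution exists for all $r$. Since $rR_r/H_0\to n-2$, the same comparison gives $|\phi-1|\leq r^{2-n+o(1)}$.

In the new metric $\Sigma_r$ has mean curvature $H=H_0/\phi$. Put $\mathcal B(r)=\int_{\Sigma_r}(H-H_0)$. Because $g_X$ is Ricci flat, $H_0'+H_0^2=R_r$. Therefore
\begin{equation}\label{monotone}
\mathcal B'(r)=\frac12\int_{\Sigma_r}R_r\frac{(\phi-1)^2}\phi\geq0 .
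\end{equation}

Glue the part of the extension between $\Sigma_\rho$ and $\Sigma_r$ to $M$. The metrics and mean curvatures agree along $\Sigma_\rho$. By Miao \cite{Miao}, the glued metric is a uniform limit of smooth metrics which differ from it only on strips of vanishing width about $\Sigma_\rho$, and whose scalar curvatures are uniformly bounded below. The negative parts of their scalar curvatures thus tend to zero in $L^{n/2}$. Apply (\ref{scalar}) to these metrics with $r$ fixed and large. By the Sobolev inequality, the negative part of $\int Rw^2$ is absorbed up to an error that tends to zero. On $\Sigma_r$ we use
\[
(H-H_0)w^2\geq(H-H_0)-|H-H_0|\big(2|w-1|+(w-1)^2\big)
\]
and Young's inequality. In the limit we obtain
\[
\mathcal B(r)\leq C\int_{\Sigma_r}\frac{(H-H_0)^2}{H_0}\leq r^{2-n+o(1)} .
\]
Together with (\ref{monotone}) this gives $\mathcal B(\rho)\leq0$, as claimed.

If $\mathcal B(\rho)=0$, then $\phi\equiv1$ by (\ref{monotone}), so $H=H_0$ on $\partial M$. Theorem \ref{main}, applied to $M$ itself, gives a spinor with $\cE(\Psi)=0$ and $\Psi=\Psi_0$ on $\partial M$. It has unit length and is Lipschitz. Since $\vartheta_1d=0$ and $M$ is connected, $d\equiv0$. Lemma \ref{isometry} gives a local isometry $M\to X$ which is the identity on the boundary and maps $\nu$ to $\partial_r$. Extending it by the identity, we obtain a Riemannian covering $M\cup(X\setminus X_\rho)\to X$. Points with large $r$ have exactly one preimage, so this map is an isometry. Hence $M$ is isometric to $X_\rho$. The converse is clear.
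\end{proof}

\subsection{Proof of $L^p$ rigidity}
The hypotheses of theorem \ref{rigidity} give no control on derivatives of $g$. We gain it from the Ricci DeTurck flow, using an $L^p$ estimate modeled on \cite[Section 5]{App}.

\begin{proof}[Proof of theorem \ref{rigidity}]
Since $g-g_X$ is bounded near infinity, we may take $p=\frac n{n-2}\in(1,2]$. Let $\bar g=\eta_\rho g+(1-\eta_\rho)g_X$ for a large fixed $\rho$. Its curvature is bounded together with all derivatives, its Ricci tensor has compact support, and $|g-\bar g|_{\bar g}\leq C(n)\epsilon$. We now take norms and derivatives with respect to $\bar g$.

If $\epsilon(n)$ is small, then by Simon \cite{Sim} there is a Ricci DeTurck flow $(g_t)_{0\leq t\leq t_0}$ with background $\bar g$ and $g_0=g$. The difference $h=g_t-\bar g$ satisfies
\[
|h|\leq C(n)\epsilon,\qquad|\nabla^jh|\leq C_jt^{-j/2}.
\]
As $g$ is smooth, the flow is smooth up to $t=0$ by local parabolic estimates (see \cite[Section 4]{App}). The DeTurck vector field is $O(t^{-1/2})$, so it generates diffeomorphisms which pull $g_t$ back to a smooth complete Ricci flow starting at $g$. Such flows preserve non-negative scalar curvature, without any curvature bound \cite{Chen}. Hence $R_{g_t}\geq0$.

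The flow equation has the form
\[
\partial_th=\nabla_i(g_t^{ij}\nabla_jh)+\mathcal R,\qquad|\mathcal R|\leq C(n)|\nabla h|^2+C|h|+2|Ric_{\bar g}| .
\]
For small $\delta,\delta'>0$ let $|h|_\delta=(|h|^2+\delta)^{1/2}\leq1$ and $\psi=e^{-\delta'\dist(\cdot,o)}$, where $o\in M$ is fixed. We test the equation with $\psi|h|_\delta^{p-2}h$. The principal part contributes at most
\[
-\frac{p-1}2\int\psi|h|_\delta^{p-2}|\nabla h|^2+C\int\psi|h|_\delta^{p-1}|\nabla h| .
\]
For small $\epsilon(n)$, half of the negative term absorbs the contribution of $C(n)|\nabla h|^2$. By Young's inequality and $|h|_\delta^{p-2}\geq1$ we get
\[
\frac d{dt}\int\psi|h|_\delta^p+c\int\psi|\nabla h|^2\leq C\int\psi|h|_\delta^p+C ,
\]
with constants independent of $\delta$ and $\delta'$. Apply Grönwall's inequality, and let first $\delta\to0$ and then $\delta'\to0$. This shows that $h\in L^p$ for all $t$, and that $\nabla h\in L^2$ for almost all $t$.

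Fix such a $t>0$. Since $h$ and $\nabla h$ are also bounded, $g_t$ satisfies (\ref{decay}). Integrating by parts in (\ref{massdef}) gives
\[
|\mass_\rho|\leq\frac C{\rho^2}\int_{\mathcal A_\rho}|h|\leq C\norm h_{L^{n/(n-2)}(\mathcal A_\rho)}\to0\qquad\text{as }\rho\to\infty .
\]
By theorem \ref{pmt}, $(M,g_t)$ is isometric to $(X,g_X)$. So $g_t$ is Ricci flat for almost all $t$, and by continuity for all $t$. The associated Ricci flow is therefore constant. Hence $(M,g)$ is isometric to $(M,g_t)$, and thus to $(X,g_X)$.
\end{proof}

\end{document}
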